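\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbf T}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Spherical and wonderful varieties for quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive complex group, and $U$ its quantized enveloping algebra at a parameter which is not a root of unity. We classify the analogues for $U$ of the quasi-affine spherical homogeneous spaces by explicit data, called {\em quantum spherical systems}. This is the quantum counterpart of Luna's classification, and the proof is uniform in the type of $G$. We deduce that every Poisson homogeneous structure on a quasi-affine spherical homogeneous space can be quantized. We also determine, in terms of their spherical systems, which wonderful varieties can be quantized.
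\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected reductive complex group. Luna conjectured that wonderful varieties, and with them all spherical varieties, are classified by spherical systems. He settled type $\mathsf A$ in \cite{L01}, and Bravi and Pezzini added type $\mathsf D$ in \cite{BP05}. The general case is due to Losev for uniqueness (\cite{Lo09a}) and to Bravi and Pezzini for existence (\cite{BP16}, see also \cite{CF09}).

Here we solve the same problem for the Drinfeld--Jimbo quantum group of $G$. Affine spherical varieties are replaced by multiplicity free module algebras. Theorem~\ref{main} classifies those which correspond to homogeneous spaces. The invariants are a quantum torus and two of its elements for each simple root, subject to four axioms.

Several families of such algebras are known. Among them are the spheres of Podle\'s (\cite{P87}), the quantum symmetric spaces of Noumi and Letzter (\cite{N96}, \cite{Le99}), and the flat quantum symmetric algebras classified by Zwicknagl (\cite{Z09}). The closest earlier work is that of Letzter and its extension to generalized Satake diagrams by Regelskis and Vlaar (\cite{RV20}). Our result says that every quantum spherical space is governed by generators of Letzter's shape, with two changes: the parameters need not commute, and the involution of the Satake diagram becomes a partially defined injection.

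We give two applications. Poisson homogeneous spaces for the standard Poisson--Lie structure of $G$ were described by Drinfeld and Karolinsky (\cite{D93}, \cite{Ka00}), and their quantization has been obtained in special cases (for instance \cite{EK95}, \cite{M07}). We prove that it always exists for quasi-affine spherical spaces (Theorem~\ref{poisson}). Next, the wonderful compactification of an adjoint group was quantized by Ganev (\cite{G19}). We find the exact condition on a spherical system under which the corresponding wonderful variety, that is its total coordinate ring, can be quantized (Theorem~\ref{wonderful}).

The classification rests on one observation. After the highest weight vectors are inverted, conjugation by them splits the natural filtration, so the big cell has canonical coordinates. A factorization of module algebras of a related kind appears in \cite{BS19}. Our treatment of derivations adapts the known argument for quantum tori (\cite{OP95}).

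\section{The classification of quantum spherical algebras}

\subsection{Quantum spherical algebras}

Let $T\subset B\subset G$ be a maximal torus and a Borel subgroup, $\mathfrak X$ the character group of $T$, and $S$ the set of simple roots. Fix a positive definite invariant form $(\ ,\ )$ on $\mathfrak X$ with integer values, such that $d_\alpha=(\alpha,\alpha)/2$ is an integer for all $\alpha\in S$. Let $k$ be a field of characteristic zero and $q\in k^\times$ not a root of unity. Put $q_\alpha=q^{d_\alpha}$.

We follow the conventions of \cite{J96}. A module over the quantum group $U$ is a vector space graded by weights in $\mathfrak X$, on which $K_\lambda$ acts in weight $\nu$ by $q^{(\lambda,\nu)}$. It carries operators $E_\alpha,F_\alpha$ of weights $\alpha,-\alpha$ satisfying
\begin{equation}\label{EF}
[E_\alpha,F_\beta]=\delta_{\alpha\beta}\,\frac{K_\alpha-K_\alpha^{-1}}{q_\alpha-q_\alpha^{-1}}
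\end{equation}
and the Serre relations. Those for the $F$'s require, for $\alpha\neq\beta$, the vanishing of
\[
S_{\alpha\beta}=\sum_{j=0}^m(-1)^j\begin{bmatrix}m\\ j\end{bmatrix}_{q_\alpha}F_\alpha^{m-j}F_\beta F_\alpha^j,\qquad m=1-\langle\alpha^\vee,\beta\rangle .
\]
A \textit{module algebra} is an associative unital algebra and a $U$-module, such that weights add under multiplication and
\[
E_\alpha(vw)=E_\alpha(v)w+K_\alpha(v)E_\alpha(w),\qquad F_\alpha(vw)=F_\alpha(v)K_\alpha^{-1}(w)+vF_\alpha(w).
\]
Finite dimensional modules are semisimple. The simple one $V_\lambda$ is generated by a highest weight vector $x_\lambda$ subject to the relations $F_\alpha^{\langle\alpha^\vee,\lambda\rangle+1}x_\lambda=0$ (\cite[Chapters 5 and 6]{J96}).

\begin{definition}
A \textit{quantum spherical algebra} is a nonzero module algebra $A$ which is a direct sum of pairwise nonisomorphic modules $V_\lambda$, and in which any product of highest weight vectors is nonzero.
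\end{definition}

The last condition holds if $A$ has no zero divisors. The highest weights of $A$ form a monoid, the \textit{weight monoid}. By Lemma~\ref{ore} below, inverting all highest weight vectors gives a module algebra $A^\circ$, the \textit{big cell}. The sum of the finite dimensional submodules of $A^\circ$ is again a quantum spherical algebra, with the same big cell. We call $A$ \textit{maximal} if it equals this sum. In the classical setting the maximal algebras are exactly the rings $\C[G/H]$ with $G/H$ spherical and quasi-affine.

\subsection{Quantum spherical systems}

Let $\Xi\subset\mathfrak X$ be a subgroup generated by dominant weights. A \textit{quantum torus} is a $\Xi$-graded algebra $\T$ in which each $\T_\lambda$ is spanned by one invertible element $x_\lambda$. We put $\T_\lambda=0$ for $\lambda\notin\Xi$. Define bicharacters of $\Xi$ by
\[
x_\lambda x_\mu=\omega(\lambda,\mu)\,x_\mu x_\lambda,\qquad \phi(\lambda,\mu)=\omega(\lambda,\mu)\,q^{(\lambda,\mu)} .
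\]
Since $\phi(\gamma,\gamma)=q^{(\gamma,\gamma)}$, we have the following two facts.
\begin{gather}
\text{The maps $\mu\mapsto\phi(\cdot,\mu)$ and $\mu\mapsto\phi(\mu,\cdot)$ are injective.}\label{inj}\\
\text{If $\gamma\in\Xi$ and $\phi(\cdot,\gamma)=q^{2(\cdot,\gamma)}$, then $\gamma=0$.}\label{zero}
\end{gather}

Let $S^p$ be the set of simple roots orthogonal to $\Xi$. Let $L$ be the corresponding Levi subgroup and $w_L$ the longest element of its Weyl group. The \textit{level} of $\sum n_\alpha\alpha$ is the sum of the $n_\alpha$ with $\alpha\notin S^p$.

A simple root $\alpha\notin S^p$ is \textit{linked} if there is $\tau(\alpha)\in S\setminus S^p$ such that
\begin{equation}\label{link}
\gamma_\alpha:=\alpha+w_L\tau(\alpha)\in\Xi\qquad\text{and}\qquad \phi(\cdot,\gamma_\alpha)=q^{2(\cdot,\alpha)} .
\end{equation}
By \eqref{inj} the root $\tau(\alpha)$ is unique, and by \eqref{zero} the map $\tau$ is injective. Evaluating \eqref{link} at $\gamma_\alpha$ shows that $\alpha$ and $\tau(\alpha)$ have the same length.

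For a linked $\alpha$ put $u_\alpha=E_{\tau(\alpha)}u'$. Here $u'$ is the monomial in the $E_\beta$, $\beta\in S^p$, which carries a lowest weight vector to a highest weight vector in the simple $L$-module of highest weight $-\tau(\alpha)$, following a fixed reduced expression of $w_L$. Thus $u_\alpha$ has weight $\gamma_\alpha-\alpha$.

A family of \textit{parameters} consists of elements $b_\alpha\in\T_{-\alpha}$ and $c_\alpha\in\T_{-\gamma_\alpha}$ for $\alpha\in S$, where $c_\alpha=0$ if $\alpha$ is not linked. Put $c_{\alpha\beta}=c_\alpha$ if $\gamma_\alpha=\alpha+\beta$, and $c_{\alpha\beta}=0$ otherwise. We call $\alpha$ a \textit{loop} if $c_{\alpha\alpha}\neq0$. In this case $c_\alpha$ is central in $\T$, and we define $t_\alpha\in\bar k^\times$, up to inversion, by
\[
(q_\alpha^2-1)\,b_\alpha^2=(t_\alpha+2+t_\alpha^{-1})\,c_\alpha .
\]

For $\alpha\in S$ and $\lambda\in\Xi$ write
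\[
n=\langle\alpha^\vee,\lambda\rangle,\qquad Q_n=\{q_\alpha^{n},q_\alpha^{n-2},\ldots,q_\alpha^{-n}\},\qquad y=\begin{cases}\omega(\alpha,\lambda)&\text{if }\alpha\in\Xi,\\ 1&\text{otherwise.}\end{cases}
\]
Let $\Gamma_\alpha$ be the set of $\lambda\in\Xi$ such that $n\geq0$ and one of the following holds:
\begin{itemize}
\item[-] $b_\alpha=0$ and $\alpha$ is not a loop;
\item[-] $y\in Q_n$;
\item[-] $\alpha$ is a loop and $t_\alpha y\in Q_n$.
\end{itemize}

\begin{definition}
A quantum torus with a family of parameters is a \textit{quantum spherical system} if the following hold for all distinct $\alpha,\beta\in S$.
\begin{itemize}
\item[(Q1)] The set $\Gamma=\bigcap_{\alpha\in S}\Gamma_\alpha$ generates $\Xi$.
\item[(Q2)] If $\alpha,\beta$ span a diagram of type $\mathsf A_2$ and $\gamma_\alpha=2\alpha+\beta$, then $c_\alpha=0$.
\item[(Q3)] If $c_{\alpha\beta}=c_{\beta\alpha}=0$ and $b_\beta\neq0$, then $-\beta\in\Gamma_\alpha$.
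\item[(Q4)] Suppose $c_{\alpha\beta}\neq0$. If $b_\alpha$ or $b_\beta$ is nonzero, then $c_\alpha=(q_\alpha^2-1)b_\beta b_\alpha$. If both are zero and $\alpha\perp\beta$, then $c_{\beta\alpha}=c_{\alpha\beta}$.
\end{itemize}
An isomorphism of systems is an isomorphism of $\mathfrak X$-graded algebras preserving the parameters.
\end{definition}

\begin{theorem}\label{main}
Let $A$ be a quantum spherical algebra, and $\T\subset A^\circ$ the quantum torus spanned by the highest weight vectors. There are a canonical algebra retraction $\eps\colon A^\circ\to\T$ and unique parameters such that, for all $v\in A^\circ$ and $\alpha\in S$,
\begin{equation}\label{normal}
\eps(F_\alpha v)=\eps(v)\,b_\alpha-b_\alpha\,K_\alpha^{-1}\eps(v)+(q_\alpha-q_\alpha^{-1})\,c_\alpha\,K_\alpha^{-1}\eps(u_\alpha v).
\end{equation}
They form a quantum spherical system. This gives a bijection between maximal quantum spherical algebras and quantum spherical systems, both up to isomorphism. The weight monoid of the maximal algebra is $\Gamma$.
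\end{theorem}

An arbitrary quantum spherical algebra is a sum of simple submodules of a maximal one. It is therefore determined by its system and its weight monoid. We do not discuss which submonoids of $\Gamma$ occur.

\begin{remark}
Suppose that $b_\alpha\neq0$ and $\alpha$ is not a loop. By (Q1) we can write $\phi(\alpha,\cdot)=q_\alpha^{2\delta^+}$ and $\phi(\cdot,\alpha)=q_\alpha^{2\delta^-}$ for integral functionals $\delta^\pm$ on $\Xi$. They satisfy $\delta^\pm(\alpha)=1$ and $\delta^++\delta^-=\alpha^\vee$, and $\Gamma_\alpha=\{\delta^\pm\geq0\}$. So the two colours of a simple spherical root appear as a row and a column of $\phi$, and Luna's axiom (A2) becomes an identity. Axiom (Q2) is the exclusion which occurs in the generalized Satake diagrams of \cite{RV20}.
\end{remark}

\section{Reduction to a normal form}

\subsection{The big cell}

Let $A$ be a quantum spherical algebra. The \textit{depth} of a vector of weight $\nu$ in $V_\mu$ is $\mu-\nu\in\N S$. Let $A_{\leq h}$ be the subspace killed by all products of $h+1$ operators $E_\alpha$. It is spanned by the vectors whose depth has height at most $h$.

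This is an algebra filtration. The graded algebra $\gr A$ is the module $A$, with only the top components $V_\lambda\otimes V_\mu\to V_{\lambda+\mu}$ of the product retained. In $\gr A$ we have
\begin{equation}\label{comm}
x_\lambda K_\lambda(v)=\phi(\lambda,\mu)\,v\,x_\lambda\qquad(v\in V_\mu).
\end{equation}
Indeed both sides are maps $V_\mu\to V_{\lambda+\mu}$ which preserve the depth, commute with all $E_\alpha$ and agree on $x_\mu$.

\begin{lemma}\label{ore}
The highest weight vectors of $A$ form an Ore set of regular elements, and the localization $A^\circ$ is a module algebra. The common kernel of the $E_\alpha$ in $A^\circ$ is a quantum torus.
\end{lemma}

\begin{proof}
Let $x=x_\lambda$. The kernels of left and right multiplication by $x$ are graded and stable under the $E_\alpha$. They contain no highest weight vector, so they are zero. By \eqref{comm} and induction on $h$ we have $x^{h+1}A_{\leq h}\subset Ax$ and $A_{\leq h}x^{h+1}\subset xA$. This gives the Ore conditions.

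Twisted derivations extend uniquely to $A^\circ$. Each defining relation of $U$ is itself a twisted derivation (for the Serre relations see \cite[Chapter 4]{J96}), so it continues to hold. The last claim follows from $E_\alpha(vx^{-1})=E_\alpha(v)x^{-1}$.
\end{proof}

Conversely, let $\T$ be a quantum torus. Give $\bigoplus V_\lambda$, the sum over all dominant $\lambda\in\Xi$, the unique equivariant product $V_\lambda\otimes V_\mu\to V_{\lambda+\mu}$ which extends that of $\T$. Let $C=C(\T)$ be the big cell of this algebra, and write $F^0_\alpha$ for the action of $F_\alpha$ on it.

The algebra $C=\bigoplus_{\mu\in\Xi}C_\mu$ is graded by $C_\mu=\bigcup_\lambda V_\lambda x_{\mu-\lambda}$, and we call $\mu$ the \textit{degree}. The depth is the degree minus the weight, and we also speak of the level of the depth. Formula \eqref{comm} holds for all $\lambda\in\Xi$ and $v\in C_\mu$. The projection $\eps\colon C\to\T$ onto depth zero is an algebra homomorphism, and $\eps F^0_\alpha=0$.

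\begin{proposition}\label{local}
Let $A$ be a quantum spherical algebra with quantum torus $\T$. There is a canonical algebra isomorphism $A^\circ\cong C(\T)$ which preserves weights and commutes with all $E_\alpha$. Under it, the component of degree $0$ of $F_\alpha$ is $F^0_\alpha$.
\end{proposition}

\begin{proof}
Filter $A^\circ$ in the same way as $A$. Then $\gr A^\circ$ is the localization of $\gr A$, which is $C$.

The automorphisms $\theta_\lambda(v)=x_\lambda K_\lambda(v)x_\lambda^{-1}$ of $A^\circ$, for $\lambda\in\Xi$, preserve weights and commute with each other and with the $E_\alpha$. By \eqref{comm} they act on $C_\mu$ through the character $\phi(\cdot,\mu)$.

Fix a weight $\nu$. By \eqref{inj}, in weight $\nu$ the character $\phi(\cdot,\mu)$ occurs in only one step of the filtration, namely the height of $\mu-\nu$. Hence the $\theta_\lambda$ are simultaneously diagonalizable, and the symbol map sends the eigenspace of $\phi(\cdot,\mu)$ isomorphically onto $C_\mu$. The eigenspaces form an algebra grading stable under the $E_\alpha$, so this is the required isomorphism. Finally, $F_\alpha$ raises the filtration by at most one and induces $F^0_\alpha$ on $\gr A^\circ$.
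\end{proof}

\subsection{Twisted derivations}

Let $0\neq\beta\in\N S$. A \textit{$\beta$-derivation} of $C$ is an operator $\partial$ of weight $-\beta$ such that
\[
\partial(vw)=\partial(v)K_\beta^{-1}(w)+v\,\partial(w).
\]
It is \textit{invariant} if it commutes with all $E_\alpha$. Every $g\in C$ of weight $-\beta$ gives the \textit{inner} $\beta$-derivation
\[
\iota_g(v)=vg-gK_\beta^{-1}(v).
\]
If $g\in\T_{-\beta}$ then $\iota_g$ is invariant, and by \eqref{comm}
\begin{equation}\label{inner}
\iota_g(v)=(1-\phi(\beta,\mu)^{-1})\,vg\qquad(v\in C_\mu).
\end{equation}
In particular $\iota_g\neq0$ if $0\neq g\in\T_{-\beta}$.

Let $\partial$ be a $\beta$-derivation of degree $-\gamma$, let $\lambda\in\Xi$, and put $g=\partial(x_\lambda)x_\lambda^{-1}$. Apply $\partial$ to \eqref{comm}, and use \eqref{comm} again to move $x_\lambda$ to the right. This gives
\begin{equation}\label{key}
\iota_g=\bigl(q^{(\lambda,\beta)}\phi(\lambda,\gamma)^{-1}-q^{-(\lambda,\beta)}\bigr)\,\partial .
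\end{equation}

\begin{lemma}\label{structure}
Let $U^+$ be the subalgebra of $U$ generated by the $E_\alpha$.
\begin{enumerate}
\item The pairing $(u,v)\mapsto\eps(uv)$ identifies each $C_\mu$ with the graded dual of $U^+/\sum_{\beta\in S^p}E_\beta U^+$.
\item The part of level $0$ of $C$ is $\T$. The part of level $1$ of $C_0$ is the direct sum of the simple $L$-modules of highest weights $-\alpha'$, for $\alpha'\in S\setminus S^p$.
\item The algebra $C$ is generated by its parts of levels $0$ and $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The pairing identifies $V_\lambda$ with the dual of $U^+/\sum_\beta E_\beta^{\langle\beta^\vee,\lambda\rangle+1}U^+$. Pass to the limit over the dominant $\lambda\in\Xi$, noting that $\langle\beta^\vee,\lambda\rangle$ is unbounded exactly when $\beta\notin S^p$.

(2) The first claim follows from (1). The space $C_0=\bigcup V_\lambda x_\lambda^{-1}$ is a locally finite module over the quantum group of $L$. Let $v\in C_0$ be a highest weight vector for $L$ of level $1$. Then $E_{\alpha'}v\neq0$ for some $\alpha'\notin S^p$. This vector has level $0$, so $v$ has weight $-\alpha'$. By (1), each of these weight spaces is a line.

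(3) The subalgebra so generated is stable under $F^0_\beta$ for $\beta\in S^p$, since this operator preserves levels. For $\alpha\notin S^p$, apply \eqref{key} to $F_\alpha^0$ with $(\lambda,\alpha)\neq0$. It shows that $F^0_\alpha$ is inner, given by an element of level $1$. So the subalgebra is stable under all $F^0_\alpha$, and it contains every $V_\lambda$.
\end{proof}

By (1), a map with values in $C$ which commutes with all $E_\alpha$ is determined by its composition with $\eps$. By (2) and (3) the algebra $C$ is finitely generated, so a $\beta$-derivation has finitely many homogeneous components.

\begin{lemma}\label{derivations}
Let $\partial\neq0$ be an invariant $\beta$-derivation of degree $-\gamma$.
\begin{enumerate}
\item If $\gamma=\beta$, then $\partial=\iota_g$ for some $g\in\T_{-\beta}$.
\item Otherwise $\phi(\cdot,\gamma)=q^{2(\cdot,\beta)}$, and $\gamma=\beta+w_L\alpha'$ for some $\alpha'\in S\setminus S^p$. In this case $\partial$ is determined by $\beta$ up to a scalar.
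\end{enumerate}
Conversely, let $\alpha$ be linked and $0\neq c\in\T_{-\gamma_\alpha}$. There is a nonzero invariant $\alpha$-derivation $\partial_{\alpha,c}$ of degree $-\gamma_\alpha$ with
\begin{equation}\label{outer}
\eps\,\partial_{\alpha,c}(v)=(q_\alpha-q_\alpha^{-1})\,c\,K_\alpha^{-1}\eps(u_\alpha v).
\end{equation}
\end{lemma}

\begin{proof}
By invariance, the element $g$ in \eqref{key} lies in $\T$. It has weight $-\beta$ and degree $-\gamma$.

If $\gamma=\beta$, take $\lambda=\beta$. The scalar in \eqref{key} is then $1-q^{-(\beta,\beta)}\neq0$, which proves (1).

If $\gamma\neq\beta$, then $g=0$ for every $\lambda$. So $\partial$ kills $\T$, and the scalar in \eqref{key} vanishes for every $\lambda$. This is the first claim of (2), and it determines $\gamma$ by \eqref{inj}. The map $\eps\partial$ is nonzero and is supported in depth $\gamma-\beta$. It kills $(\ker\eps)^2$, hence all levels $\geq2$ by Lemma~\ref{structure}(3). So it is determined by its restriction to the part of level $1$ of $C_0$. It also kills the image of $E_\zeta$ for $\zeta\in S^p$, because $\eps E_\zeta=0$. By Lemma~\ref{structure}(2) this restriction is supported on the lowest weight line of one of the simple summands, which has weight $-w_L\alpha'$. This proves (2).

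For the converse, call $\psi(v)$ the right side of \eqref{outer}. By the choice of $u_\alpha$ we have $\psi\neq0$, and $\psi E_\zeta=0$ for $\zeta\in S^p$. By Lemma~\ref{structure}(1), the rule $\eps(u\,\partial v)=\psi(uv)$ for $u\in U^+$ defines an operator $\partial$ which commutes with $U^+$. Condition \eqref{link} can be written as
\begin{equation}\label{central}
c\,K_\alpha^{-1}K_{\gamma_\alpha-\alpha}(x)=x\,c\qquad(x\in\T).
\end{equation}
We claim that $\psi(vw)=\psi(v)K_\alpha^{-1}\eps(w)+\eps(v)\psi(w)$. Since $u_\alpha$ has level $1$, it is enough to check this when $v$ or $w$ lies in $\T$. For $w\in\T$ it is clear, and for $v\in\T$ it follows from \eqref{central}.

Now the map $v\otimes w\mapsto\partial(vw)-\partial(v)K_\alpha^{-1}(w)-v\,\partial(w)$ commutes with all $E_\zeta$, and its composition with $\eps$ is zero. Hence it vanishes.
\end{proof}

\subsection{Proof of Theorem~\ref{main}: Reduction}

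For any family of parameters define operators on $C$ by
\begin{equation}\label{F}
F_\alpha=F^0_\alpha+\iota_{b_\alpha}+\partial_{\alpha,c_\alpha},
\end{equation}
where the last term is omitted if $c_\alpha=0$. They are $\alpha$-derivations satisfying \eqref{EF} and \eqref{normal}.

\begin{proposition}\label{form}
Let $A$ be a quantum spherical algebra. Under the isomorphism $A^\circ\cong C$, the operators $F_\alpha$ have the form \eqref{F} for a unique family of parameters.
\end{proposition}

\begin{proof}
By Proposition~\ref{local} and \eqref{EF}, the difference $F_\alpha-F^0_\alpha$ is an invariant $\alpha$-derivation. Apply Lemma~\ref{derivations} to its homogeneous components. For $\alpha\in S^p$ there are none, since $\alpha\notin\Xi$ and case (2) would force $\gamma=0$. Uniqueness holds because the three terms of \eqref{F} have different degrees.
\end{proof}

It remains to decide when the operators \eqref{F} satisfy the Serre relations, and which $x_\lambda$ then generate finite dimensional modules.

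\section{The proof of the cases of rank one and two}

In this section the parameters are arbitrary and $F_\alpha$ is given by \eqref{F}. We write $p=q_\alpha$, and $[j]$ for the quantum integer in $p$.

\subsection{Rank one}

\begin{lemma}\label{rankone}
Let $\lambda\in\Xi$ with $n=\langle\alpha^\vee,\lambda\rangle\geq0$. Write formally $b_\alpha=g_1+g_2$ and $c_{\alpha\alpha}=(p^2-1)g_1g_2$, with $g_2=0$ if $\alpha$ is not a loop. Then
\begin{equation}\label{product}
F_\alpha^{n+1}x_\lambda=x_\lambda\prod_{j=0}^n(1-y^{-1}p^{2j-n})(g_1-yp^{2j-n}g_2).
\end{equation}
In particular $F_\alpha^{n+1}x_\lambda=0$ if and only if $\lambda\in\Gamma_\alpha$.
\end{lemma}

\begin{proof}
By \eqref{EF} the left side is killed by all $E_\beta$, so it equals its image under $\eps$. Write $\eps(F_\alpha^Nx_\lambda)=x_\lambda P_N$. We have $u_\alpha F_\alpha^Nx_\lambda=0$ unless $u_\alpha=E_\alpha$, and
\[
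E_\alpha F_\alpha^Nx_\lambda=[N][n-N+1]F_\alpha^{N-1}x_\lambda .
\]
So \eqref{normal} and \eqref{inner} give
\[
P_{N+1}=(1-y^{-1}p^{2N-n})\,b_\alpha P_N-(1-p^{2N})(1-p^{2N-2n-2})\,g_1g_2\,P_{N-1}.
\]
This proves \eqref{product} if $\alpha$ is not a loop.

For a loop we have $y=\pm1$, and the recursion is that of the dual $q$-Krawtchouk polynomials, as in \cite{Ko93}. Explicitly, $P_{n+1}=\det(b_\alpha-yp^{-n}J)$, where $J$ is the tridiagonal operator on polynomials in $Z$ of degree at most $n$ given by
\[
Jf(Z)=(Z^{-1}+p^{2n}g_1g_2Z)f(Z)-Z^{-1}(1-g_1Z)(1-g_2Z)f(p^2Z).
\]
For $0\leq j\leq n$ the polynomial
\[
\prod_{0\leq i<j}(1-g_1p^{2i}Z)\prod_{0\leq i<n-j}(1-g_2p^{2i}Z)
\]
is an eigenvector of $J$ with eigenvalue $g_1p^{2j}+g_2p^{2n-2j}$. These eigenvalues are distinct for generic $g_1,g_2$, and \eqref{product} follows. For the last claim, note that $g_1/g_2=t_\alpha^{\pm1}$.
\end{proof}

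\subsection{Rank two}

\begin{proposition}\label{ranktwo}
Let $\alpha\neq\beta$, $m=1-\langle\alpha^\vee,\beta\rangle$ and $\eta=m\alpha+\beta$. Then $S_{\alpha\beta}=\iota_{s_{\alpha\beta}}$, where $s_{\alpha\beta}\in\T_{-\eta}$ is as follows.
\begin{enumerate}
\item If $\alpha,\beta$ span a diagram of type $\mathsf A_2$ and $\gamma_\alpha=2\alpha+\beta$, then $s_{\alpha\beta}=-[2]c_\alpha$.
\item In all other cases with $c_{\alpha\beta}=c_{\beta\alpha}=0$, we have $s_{\alpha\beta}=F_\alpha^m(b_\beta)$.
\item Let $c_{\alpha\beta}\neq0$ and $b_\alpha=b_\beta=0$. If $\alpha\perp\beta$ then $s_{\alpha\beta}=-s_{\beta\alpha}=c_{\alpha\beta}-c_{\beta\alpha}$. Otherwise $s_{\alpha\beta}=s_{\beta\alpha}=0$.
\item Let $c_{\alpha\beta}\neq0$ and $(b_\alpha,b_\beta)\neq(0,0)$, and put $r=c_\alpha-(p^2-1)b_\beta b_\alpha$. If $\alpha\perp\beta$ then $s_{\alpha\beta}=-s_{\beta\alpha}=r$. Otherwise
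\[
s_{\alpha\beta}=(1-p^4)\,r\,b_\alpha,\qquad s_{\beta\alpha}=[2](p^{-2}-1)\,r\,b_\beta .
\]
\end{enumerate}
In particular, the Serre relations hold if and only if {\rm(Q2)}, {\rm(Q3)} and {\rm(Q4)} do.
\end{proposition}

\begin{proof}
The Leibniz rules and \eqref{EF} alone imply that $S_{\alpha\beta}$ is an invariant $\eta$-derivation (\cite[Chapter 4]{J96}).

\textit{First step: $S_{\alpha\beta}$ is inner.} Suppose it has a nonzero component of degree $-\gamma$ with $\gamma\neq\eta$. By Lemma~\ref{derivations} we have $\phi(\cdot,\gamma)=q^{2(\cdot,\eta)}$, and the component lowers the depth by some $w_L\alpha'$. The three terms of $F_\xi$ change the depth by $\xi$, $0$ and $-w_L\tau(\xi)$. Looking at the coefficient of $\alpha'$, we get $\alpha'=\tau(\xi)$ for a linked $\xi\in\{\alpha,\beta\}$. Then $\gamma-\gamma_\xi=\eta-\xi$ is a nonzero element of $\Xi$ which contradicts \eqref{zero}.

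So $S_{\alpha\beta}=\iota_{s}$ with $s\in\T_{-\eta}$. Note that $F_\alpha^m(b_\beta)$ lies in $\T_{-\eta}$ too, since it is killed by all $E_\zeta$. Hence all the formulas are trivial if $\eta\notin\Xi$, and we assume $\eta\in\Xi$. Then $\eta\perp S^p$, and $\alpha\notin S^p$ because $\langle\alpha^\vee,\eta\rangle=m+1$.

\textit{Second step: $\beta\in S^p$.} From $\langle\beta^\vee,\eta\rangle=0$ we see that $\alpha,\beta$ span a diagram of type $\mathsf A_2$. Thus $b_\alpha=b_\beta=0$. Comparing degrees, $s=0$ unless $\gamma_\alpha=\eta$. In that case $u_\alpha=E_\alpha E_\beta$, and $c_\alpha$ is central in $\T$. Since $F_\beta x_\lambda=0$ and $\eps F_\beta=0$, we get, with $n=\langle\alpha^\vee,\lambda\rangle$,
\[
\eps(S_{\alpha\beta}x_\lambda)=-[2]\,\eps(F_\alpha F_\beta F_\alpha x_\lambda)=-[2](1-p^{-2n})\,x_\lambda c_\alpha .
\]
As $\phi(\eta,\lambda)=p^{2n}$, formula \eqref{inner} gives (1).

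From now on $\beta\notin S^p$. Then $\alpha$ and $\beta$ are both orthogonal to $S^p$. If $\xi\in\{\alpha,\beta\}$ is linked, it follows that $\gamma_\xi=\xi+\tau(\xi)$ and $u_\xi=E_{\tau(\xi)}$.

\textit{Third step: $c_{\alpha\beta}=c_{\beta\alpha}=0$.} The operator $S_{\alpha\beta}$ is linear in $F_\beta$. Looking at the coefficients of the degree, only the term $\iota_{b_\beta}$ of $F_\beta$ can contribute in degree $-\eta$.

For $g$ of weight $-\zeta$ put $R_g(v)=vg$ and $L_g(v)=gK_\zeta^{-1}(v)$. The Leibniz rule gives
\[
F_\alpha R_g-q^{(\alpha,\zeta)}R_gF_\alpha=R_{F_\alpha g},\qquad F_\alpha L_g-q^{-(\alpha,\zeta)}L_gF_\alpha=L_{F_\alpha g}.
\]
The Serre polynomial is the $m$-th iterate of either of these twisted commutators. So substituting $\iota_{b_\beta}=R_{b_\beta}-L_{b_\beta}$ for $F_\beta$ in it gives $\iota_{F_\alpha^m b_\beta}$. This proves (2).

\textit{Fourth step: $c_{\alpha\beta}\neq0$ or $c_{\beta\alpha}\neq0$.} Now $\alpha$ and $\beta$ have the same length, so $m\leq2$. Neither is a loop, since $\tau$ is injective. For a noncommutative polynomial $w$ in $F_\alpha,F_\beta$, relation \eqref{EF} gives
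\[
[E_\zeta,w]=\frac{K_\zeta\, r_\zeta(w)-K_\zeta^{-1}r'_\zeta(w)}{q_\zeta-q_\zeta^{-1}}
\]
for polynomials $r_\zeta(w)$ and $r'_\zeta(w)$. The first is computed by $r_\zeta(1)=0$ and $r_\zeta(F_\xi w)=\delta_{\zeta\xi}w+q^{(\zeta,\xi)}F_\xi r_\zeta(w)$. Put $e(w)=\eps(wx_\lambda)$, and let $\theta_\lambda$ be as in the proof of Proposition~\ref{local}. By \eqref{normal} and \eqref{central},
\[
e(F_\xi w)=e(w)b_\xi+e(r_{\tau(\xi)}w)c_\xi-\theta_\xi^{-1}(e(w))b_\xi-\theta_{\gamma_\xi}^{-1}(e(r'_{\tau(\xi)}w))c_\xi .
\]
By induction, $x_\lambda^{-1}e(w)$ is a linear combination of the functions $\lambda\mapsto\phi(\gamma,\lambda)^{-1}$, for $\gamma\in\Xi\cap\N S$, with coefficients in $\T$. These functions are linearly independent by \eqref{inj}. The coefficient $\pi(w)$ of the constant function satisfies
\[
\pi(1)=1,\qquad \pi(F_\xi w)=\pi(w)b_\xi+\pi(r_{\tau(\xi)}w)c_\xi ,
\]
and by \eqref{inner} we have $s=\pi(S_{\alpha\beta})$.

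Write $a=b_\alpha$, $b=b_\beta$, $c=c_{\alpha\beta}$ and $c'=c_{\beta\alpha}$. The recursion gives
\begin{align*}
s&=ba-ab+c-c' &&(m=1),\\
s&=ba^2-[2]aba+a^2b+ca-p\,ac+[2](p\,ac'-c'a) &&(m=2).
\end{align*}
This proves (3).

If $a$ or $b$ is nonzero, then $\alpha,\beta\in\Xi$. If $c\neq0$, then \eqref{central} gives $\omega(\alpha,\beta)=p^{m+1}$, so $ab=p^{m+1}ba$ and $ac=p^{m+1}ca$. If $c'\neq0$ it gives $\omega(\alpha,\beta)=p^{-m-1}$, so $ab=p^{-m-1}ba$ and $ac'=p^{-m-1}c'a$. Thus only one of $c,c'$ is nonzero. For $m=1$ we obtain $c-(p^2-1)ba$ and $(p^2-1)ab-c'$ respectively. For $m=2$ we obtain
\[
(1-p^4)\bigl(c-(p^2-1)ba\bigr)a\qquad\text{and}\qquad [2](p^{-2}-1)\bigl(c'-(p^2-1)ab\bigr)a .
\]
This proves (4).

The last assertion follows, using Lemma~\ref{rankone} in case (2).
\end{proof}

\subsection{Proof of Theorem~\ref{main}: Conclusion}

\textit{Uniqueness.} Let $A$ be a quantum spherical algebra. Propositions~\ref{local} and~\ref{form} provide $\eps$ and the parameters. Axioms (Q2)--(Q4) hold by Proposition~\ref{ranktwo}. By Lemma~\ref{rankone}, the vector $x_\lambda$ generates a finite dimensional module exactly when $\lambda\in\Gamma$. So $\Gamma$ contains the weight monoid of $A$, which gives (Q1). By \eqref{F} the system determines the module algebra $A^\circ$, and hence $A$ if it is maximal.

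\textit{Existence.} Given a quantum spherical system, the operators \eqref{F} make $C$ a module algebra by Proposition~\ref{ranktwo}. The sum $A$ of its finite dimensional submodules is a subalgebra. By Lemma~\ref{rankone} its highest weight vectors are the multiples of the $x_\lambda$ with $\lambda\in\Gamma$. So $A$ is a quantum spherical algebra, and by (Q1) its quantum torus is $\T$.

We have $A^\circ\subset C$. By Proposition~\ref{local}, in each weight and each step of the filtration the two spaces have the same finite dimension. Hence $A^\circ=C$ and $A$ is maximal. The grading of $C$ is the one defined by the $\theta_\lambda$, so the system of $A$ is the given one. \qed

\medskip

Call \textit{roots} of a system the $\alpha$ with $b_\alpha\neq0$ and the $\gamma_\alpha$ with $c_\alpha\neq0$. By \eqref{F}, the submodule $V_\lambda\subset C$ lies in the sum of the $C_{\lambda-\gamma}$ with $\gamma$ a sum of roots. Therefore:
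\begin{equation}\label{tails}
\text{if $V_\nu\subset V_\lambda V_\mu$, then $\lambda+\mu-\nu$ is a sum of roots of the system.}
\end{equation}

\subsubsection*{Example}
Let $G=SL(2)$. For $\Xi=\Z\alpha$ the axioms put no condition on $(b_\alpha,c_\alpha)$. Up to rescaling we get one graded algebra and a projective line of further algebras, the spheres of Podle\'s. For $\Xi=\mathfrak X$, axiom (Q1) requires either $b_\alpha=c_\alpha=0$, or that $\alpha$ is a loop with $t_\alpha=q_\alpha^{j}$ for an odd $j>0$. The first case is the quantum plane. In the second, $\Gamma$ consists of the even $n\geq0$ and the odd $n\geq j$.

\section{Quantization of spherical and wonderful varieties}

Let $\OO=\C[[\hbar]]$, let $k$ be its field of fractions, and write $q^a=e^{a\hbar}$ for $a\in\C$. The $\OO$-span $V_{\lambda,\OO}$ of the vectors obtained from $x_\lambda$ by applying the $F_\alpha$ is a lattice in $V_\lambda$. Its reduction modulo $\hbar$ is the simple $G$-module of highest weight $\lambda$, with $E_\alpha,F_\alpha$ reducing to the Chevalley generators $e_\alpha,f_\alpha$ (\cite[Chapter 5]{J96}).

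Let $\cA$ be a commutative multiplicity free $G$-algebra without zero divisors. A \textit{quantization} of $\cA$ is a module algebra over $\OO$ which is a direct sum of lattices $V_{\lambda,\OO}$ and whose reduction is $\cA$. It induces the Poisson bracket $\{v,w\}=(vw-wv)/\hbar$ on $\cA$.

Let $h_\lambda$ denote multiplication by $(\lambda,\nu)$ in weight $\nu$. A Poisson bracket on $\cA$ is \textit{compatible} if it is $T$-invariant and
\begin{equation}\label{compat}
\xi\{v,w\}=\{\xi v,w\}+\{v,\xi w\}+h_\alpha(v)\,\xi(w)-\xi(v)\,h_\alpha(w)\qquad(\xi=e_\alpha,f_\alpha).
\end{equation}
This says that the action is Poisson for the standard Poisson--Lie structure of $G$. The bracket induced by a quantization is compatible.

\subsection{Poisson homogeneous spaces}

\begin{theorem}\label{poisson}
Let $G/H$ be a quasi-affine spherical homogeneous space. Every compatible Poisson bracket on $\C[G/H]$ is induced by a quantization.
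\end{theorem}

For instance, this applies to all spherical conjugacy classes of $G$, which carry such brackets (see \cite{EL06}).

Let $\Omega\colon\Xi\times\Xi\to\C$ be biadditive and skew-symmetric, and put $\Phi=\Omega+(\ ,\ )$. Let $\T$ be the quantum torus with $x_\lambda x_\mu=q^{\Omega(\lambda,\mu)/2}x_{\lambda+\mu}$, so that $\phi=q^\Phi$. Let $\T_\OO$ be the $\OO$-span of the $x_\lambda$.

Let $C_\OO$ be the set of $v\in C$ such that $\eps(uv)\in\T_\OO$ for all monomials $u$ in the $E_\alpha$. It is a subalgebra. It is spanned by the spaces $V_{\lambda,\OO}\,x_\mu$, because the reduction of $V_{\lambda,\OO}$ is simple. Its reduction $\bar C$ is therefore the classical analogue of $C$: it is commutative, it satisfies Lemma~\ref{structure}(1) and (2), and it carries a compatible bracket.

Call the parameters \textit{integral} if each of them is zero or lies in $\hbar^{-1}\T_\OO\setminus\T_\OO$. By \eqref{inner} and \eqref{outer}, the operators \eqref{F} then preserve $C_\OO$. Their reductions depend only on the parameters modulo $\T_\OO$, and each nonzero parameter contributes a nonzero term.

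\begin{lemma}\label{lattice}
Consider a quantum spherical system with integral parameters, and let $A$ be a $U$-stable subalgebra of its maximal algebra. Then $A\cap C_\OO$ is a quantization of its image in $\bar C$.
\end{lemma}

\begin{proof}
The sum of the lattices generated by the $x_\lambda\in A$ is contained in $A\cap C_\OO$ and spans $A$. Its reduction injects into $\bar C$, since no highest weight vector maps to zero. Hence it equals $A\cap C_\OO$.
\end{proof}

\begin{proposition}\label{classical}
Let $\cA$ be as above, with a compatible bracket, and let $\cA^\circ$ be its localization at the highest weight vectors. There is a quantum spherical system with integral parameters such that $\cA^\circ\cong\bar C$, compatibly with the brackets and with the action of the Lie algebra of $G$. Moreover, $\Gamma_\alpha$ is the set of $\lambda$ such that $f_\alpha$ acts nilpotently on $x_\lambda$.
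\end{proposition}

\begin{proof}
\textit{First step.} By \eqref{compat} the bracket of two highest weight vectors is killed by all $e_\alpha$. So $\{x_\lambda,x_\mu\}=\Omega(\lambda,\mu)x_\lambda x_\mu$ for a form $\Omega$ as above. The operators
\[
\vartheta_\lambda=x_\lambda^{-1}\{x_\lambda,\cdot\}+h_\lambda
\]
are commuting derivations of the product and of the bracket of $\cA^\circ$. By \eqref{compat} they commute with the $e_\alpha$. They multiply $x_\mu$ by $\Phi(\lambda,\mu)$, so they act by the same scalar in degree $\mu$ of $\gr\cA^\circ=\bar C$.

Since $\Phi(\gamma,\gamma)\neq0$ for $\gamma\neq0$, the proof of Proposition~\ref{local} identifies $\cA^\circ$ with $\bar C$, and makes the bracket homogeneous. The difference of the two brackets commutes with the $e_\alpha$, preserves the depth, and vanishes in depth zero. Hence it is zero.

\textit{Second step.} Let $\partial$ be the component of degree $-\gamma$ of $f_\alpha$, and put $g=\partial(x_\lambda)x_\lambda^{-1}$. It satisfies \eqref{compat} in place of $\xi$. Taking $v=x_\lambda$ there gives the analogue of \eqref{key}:
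\[
\bigl(\Phi(\lambda,\gamma)-2(\lambda,\alpha)\bigr)\,\partial(w)=\{g,w\}-g\,h_\alpha(w).
\]
For $\gamma=0$ this shows, as in Lemma~\ref{structure}(3), that levels $0$ and $1$ generate $\bar C$ as a Poisson algebra.

For $\gamma\neq0$ the derivation $\partial$ commutes with the $e_\beta$, and we argue as in Lemma~\ref{derivations}. If $\gamma=\alpha$, taking $\lambda=\alpha$ shows that $\partial$ is the reduction of some $\iota_b$ with $b\in\hbar^{-1}\T_\OO$. Otherwise, if $\partial\neq0$, then $\partial$ kills all $x_\lambda$ and $\Phi(\cdot,\gamma)=2(\cdot,\alpha)$. The map $\eps\partial$ kills products and brackets of elements of $\ker\eps$, hence all levels $\geq2$. It follows as before that $\alpha$ is linked, $\gamma=\gamma_\alpha$, and $\partial$ is the reduction of some $\partial_{\alpha,c}$.

So there are integral parameters such that $F_\alpha$ reduces to $f_\alpha$ for all $\alpha$. We now correct the $c_\alpha$ by elements of $\T_\OO$, which does not affect this property.

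\textit{Third step.} Suppose that $\alpha$ is not a loop. Then the product \eqref{product} is zero modulo $\hbar$ only if it is zero, because its factors are of the form $(1-q^a)b_\alpha$ with $a\in\C$.

Suppose that $\alpha$ is a loop. Then $y=1$, and $g_1,g_2$ both have order exactly $\hbar^{-1}$. For even $n$ the product is zero. For odd $n$ it is zero modulo $\hbar$ only if $t_\alpha$ reduces to $1$. In that case we correct $c_\alpha$ so that $t_\alpha=q_\alpha$, and the product vanishes for all odd $n$.

After this, $\Gamma_\alpha$ is as stated for every $\alpha$. Axiom (Q1) follows.

\textit{Fourth step.} The $f_\alpha$ satisfy the classical Serre relations, so each $\iota_{s_{\alpha\beta}}$ is zero modulo $\hbar$. By \eqref{inner} this means that $s_{\alpha\beta}\in\T_\OO$. We go through the cases of Proposition~\ref{ranktwo}.

Case (1) gives $c_\alpha=0$, which is (Q2). Case (2) gives $f_\alpha^m(x_{-\beta})=0$ whenever $b_\beta\neq0$, which is (Q3) by the third step. Case (3) gives $c_{\alpha\beta}-c_{\beta\alpha}\in\T_\OO$ if $\alpha\perp\beta$, and case (4) gives $r\in\T_\OO$. In these two cases we correct $c_\alpha$ so that (Q4) holds. Each $\alpha$ has only one $\tau(\alpha)$, and these $\alpha$ are not loops, so the corrections do not interfere with each other or with the third step.
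\end{proof}

\begin{proof}[Proof of Theorem~\ref{poisson}]
Apply Proposition~\ref{classical} to $\cA=\C[G/H]$. The operator $f_\alpha$ is nilpotent on the rational function $x_\lambda$ exactly when $x_\lambda$ has no pole along the colours moved by $\alpha$. So $\Gamma$ is the weight monoid of $\cA$. Now apply Lemma~\ref{lattice} to the maximal algebra.
\end{proof}

\subsection{Wonderful varieties}

Let $X$ be a wonderful variety for a simply connected semisimple group whose centre acts trivially. Let $(S^p,\Sigma,\mathbf A)$ be its spherical system, $\Delta$ its set of colours, and $\Delta(\alpha)$ the set of colours moved by $\alpha$. We use Luna's axioms in the form given in \cite{BP05}.

Let $\cR$ be the total coordinate ring of $X$. From now on $G$ is the product of the given group with the torus whose character group is $\operatorname{Pic}X$. We need the following facts (\cite{B07}, \cite{L01}, and \cite[Section 5]{Kn91} for the last one).
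\begin{itemize}
\item[-] The ring $\cR$ is the coordinate ring of an affine spherical $G$-variety. Its highest weight vectors span a polynomial ring in the canonical sections $x_D$ of the colours and $z_\sigma$ of the boundary divisors.
\item[-] The weights $\lambda_D$, $\zeta_\sigma$ of these sections form a basis of the lattice $\Xi$ of $\cR$. Let $\rho_D$, $v_\sigma$ be the dual basis. We have $\Xi\cap\Z S=\Z\Sigma$. On this sublattice $\rho_D$ is the usual functional of $D$, and $v_\sigma(\sigma')=-\delta_{\sigma\sigma'}$.
\item[-] The colours of $\operatorname{Spec}\cR$ correspond to $\Delta$ and have functionals $\rho_D$. On $\Xi$ we have $\alpha^\vee=\sum_{D\in\Delta(\alpha)}\rho_D$, except that $\alpha^\vee=2\rho_D$ if $2\alpha\in\Sigma$.
\item[-] The \textit{tail cone} of $\cR$, spanned by the $\lambda+\mu-\nu$ such that $V_\nu\subset V_\lambda V_\mu$, is the cone spanned by $\Sigma$.
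\end{itemize}

A spherical root $\sigma=\alpha_1+\dots+\alpha_n$ with support of type $\mathsf A_n$, $n\geq1$, is said to be of type $a_n$. The simple roots of its support move two colours in all. An \textit{orientation} labels these two colours as $D^+_\sigma$ and $D^-_\sigma$, for each such $\sigma$. Given an orientation, put
\[
\kappa_\sigma=\tfrac12(\sigma,\sigma)\,(\rho_{D_\sigma^+}-\rho_{D_\sigma^-})
\]
if $\sigma$ is of type $a_n$, and $\kappa_\sigma=0$ for the other spherical roots.

\begin{theorem}\label{wonderful}
The ring $\cR$ has a quantization if and only if it has a compatible Poisson bracket, and if and only if the following two conditions hold.
\begin{itemize}
\item[(W1)] Every $\sigma\in\Sigma$ has level at most $2$, and the roots in $\supp(\sigma)\setminus S^p$ have the same length.
\item[(W2)] There is an orientation such that $\kappa_\sigma(\sigma')=-\kappa_{\sigma'}(\sigma)$ for all $\sigma,\sigma'\in\Sigma$.
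\end{itemize}
\end{theorem}

\textit{How to read Table~\ref{T1}.} The table lists all possible spherical roots (\cite{A83}, \cite{L01}), with the part of the support lying outside $S^p$, and says whether (W1) holds. Suppose that it holds and that $\sigma\notin S$. Write $\supp(\sigma)\setminus S^p=\{\alpha,\alpha'\}$, allowing $\alpha=\alpha'$. One reads from the table that $\alpha+w_L\alpha'$ equals $\sigma$ if the level is $2$, and $2\sigma$ if the level is $1$.

\begin{table}[ht]
\caption{Spherical roots and condition (W1).}\label{T1}
\begin{small}
\begin{tabular}{|l|l|l|l|}
\hline
Support & Spherical root & Outside $S^p$ & (W1)\\
\hline\hline
$\mathsf A_1$ & $\alpha_1$ or $2\alpha_1$ & $\alpha_1$ & yes\\
$\mathsf A_1\times\mathsf A_1$ & $\alpha_1+\alpha_1'$ & $\alpha_1,\alpha_1'$ & if $d_{\alpha_1}=d_{\alpha_1'}$\\
$\mathsf A_n$, $n\geq2$ & $\alpha_1+\dots+\alpha_n$ & $\alpha_1,\alpha_n$ & yes\\
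$\mathsf B_n$, $n\geq2$ & $\alpha_1+\dots+\alpha_n$ or its double & $\alpha_1$ & yes\\
$\mathsf B_n$, $n\geq2$ & $\alpha_1+\dots+\alpha_n$ & $\alpha_1,\alpha_n$ & no\\
$\mathsf B_3$ & $\alpha_1+2\alpha_2+3\alpha_3$ & $\alpha_3$ & no\\
$\mathsf C_n$, $n\geq3$ & $\alpha_1+2\alpha_2+\dots+2\alpha_{n-1}+\alpha_n$ & $\alpha_2$ & yes\\
$\mathsf C_n$, $n\geq3$ & $\alpha_1+2\alpha_2+\dots+2\alpha_{n-1}+\alpha_n$ & $\alpha_1,\alpha_2$ & no\\
$\mathsf D_n$, $n\geq3$ & $2\alpha_1+\dots+2\alpha_{n-2}+\alpha_{n-1}+\alpha_n$ & $\alpha_1$ & yes\\
$\mathsf F_4$ & $\alpha_1+2\alpha_2+3\alpha_3+2\alpha_4$ & $\alpha_4$ & yes\\
$\mathsf G_2$ & $2\alpha_1+\alpha_2$ & $\alpha_1$ & yes\\
$\mathsf G_2$ & $4\alpha_1+2\alpha_2$ & $\alpha_1$ & no\\
$\mathsf G_2$ & $\alpha_1+\alpha_2$ & $\alpha_1,\alpha_2$ & no\\
\hline
\end{tabular}
\end{small}
\end{table}

\begin{proof}[Proof of Theorem~\ref{wonderful}]
\textit{Necessity.} A quantization induces a compatible bracket. So suppose that $\cR$ has such a bracket, and take the system given by Proposition~\ref{classical}.

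We first show that its roots lie in $\N\Sigma$. The ring $\cR'=\cR[x_D^{-1}\colon D\in\Delta]$ is stable under the $f_\alpha$ and the $\vartheta_{\lambda_D}$. It is also stable under $\vartheta_{\zeta_\sigma}$, which by \eqref{compat} commutes with all $e_\alpha$ and $f_\alpha$. Hence $\cR'$ is a graded subspace of $\bar C$, namely the sum of the $\bar C_\mu$ with $v_\sigma(\mu)\geq0$ for all $\sigma$. Let $\gamma$ be a root of the system. The corresponding component of $f_\alpha$ preserves $\cR'$ and kills the $z_\sigma$. So it is nonzero on some $\bar C_\mu$ with all $v_\sigma(\mu)=0$. This gives $v_\sigma(\gamma)\leq0$ for all $\sigma$, that is $\gamma\in\N\Sigma$.

On the other hand, \eqref{tails} holds also in $\bar C$, so $\Sigma$ lies in the cone spanned by the roots of the system. Hence each $\sigma\in\Sigma$ has a multiple which is such a root. It is enough to show that (W1) holds and that $\Omega(\sigma,\cdot)=\kappa_\sigma$ for some orientation, since (W2) then follows from the skew-symmetry of $\Omega$.

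If $\sigma\notin S$, this multiple is some $\gamma_\alpha$. This gives (W1). Moreover, \eqref{link} reads
\begin{equation}\label{omega}
\Omega(\gamma_\alpha,\cdot)=d_\alpha\bigl(\tau(\alpha)^\vee-\alpha^\vee\bigr)\quad\text{on }\Xi.
\end{equation}
If $\sigma$ is of type $a_n$, the right side is $\kappa_\sigma$ for the orientation in which $\alpha$ moves $D_\sigma^-$. In the other cases it is zero, because either $\tau(\alpha)=\alpha$ or these two roots move the same colour.

If $\sigma=\alpha\in S$, let $\Delta(\alpha)=\{D,D'\}$. Then $\Gamma_\alpha=\{\rho_D\geq0,\ \rho_{D'}\geq0\}$. This set does not contain $\lambda_D-\lambda_{D'}$, which is orthogonal to $\alpha$. So $\alpha$ is not a loop and $b_\alpha\neq0$. The functionals $\Phi(\alpha,\cdot)/2d_\alpha$ and $\Phi(\cdot,\alpha)/2d_\alpha$ therefore take values in $\N$ on the basis of $\Xi$. They are nonzero, and their sum is $\rho_D+\rho_{D'}$. So they are $\rho_D$ and $\rho_{D'}$ in some order, and $\Omega(\alpha,\cdot)=\kappa_\alpha$ for the corresponding orientation.

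\textit{Sufficiency: the system.} Assume (W1) and (W2). The $\sigma\in\Sigma$ and the $\lambda_D$ form a basis of $\Xi$. By (W2) there is a skew-symmetric form $\Omega$ with $\Omega(\sigma,\cdot)=\kappa_\sigma$ and $\Omega(\lambda_D,\lambda_{D'})=0$. For $\alpha\in\Sigma\cap S$ we then have
\begin{equation}\label{rowcol}
\Phi(\alpha,\cdot)=2d_\alpha\,\rho_{D^+_\alpha},\qquad \Phi(\cdot,\alpha)=2d_\alpha\,\rho_{D^-_\alpha}.
\end{equation}

Suppose that distinct $\alpha,\beta\in\Sigma\cap S$ move a common colour. By axioms (A1) and (A2) it is unique, and it is the only colour of either root which is positive on the other. By \eqref{rowcol},
\[
d_\alpha\,\rho_{D^+_\alpha}(\beta)=d_\beta\,\rho_{D^-_\beta}(\alpha),
\]
and likewise with $\alpha$ and $\beta$ exchanged. So $d_\alpha=d_\beta$ and, after exchanging the two roots if necessary, $D^+_\alpha=D^-_\beta$. Then \eqref{rowcol} shows that $\alpha$ is linked, with $\tau(\alpha)=\beta$.

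We choose the following parameters, all others being zero.
\begin{itemize}
\item[-] For $\alpha\in\Sigma\cap S$, put $b_\alpha=\hbar^{-1}x_{-\alpha}$.
\item[-] For $\alpha,\beta\in\Sigma\cap S$ with $D^+_\alpha=D^-_\beta$, put $c_\alpha=(q_\alpha^2-1)b_\beta b_\alpha$.
\item[-] For $\sigma\in\Sigma\setminus S$, put $c_\alpha=\hbar^{-1}x_{-\gamma_\alpha}$ for each $\alpha\in\supp(\sigma)\setminus S^p$. If $\sigma$ is of type $a_n$, do this only for the root $\alpha$ which moves $D^-_\sigma$.
\end{itemize}
In the third item $\alpha$ is linked and $\gamma_\alpha\in\{\sigma,2\sigma\}$, by Table~\ref{T1} and \eqref{omega}. No $c_\alpha$ is defined twice, because $\gamma_\alpha$ is unique and $\Sigma$ is linearly independent. The parameters are integral.

The loops are the $\alpha$ with $2\alpha\in\Sigma$, and $\alpha^\vee$ is even on $\Xi$ for them. Together with \eqref{rowcol}, this gives for every $\alpha\in S$
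\[
\Gamma_\alpha=\{\lambda\in\Xi\colon\rho_D(\lambda)\geq0\text{ for all }D\in\Delta(\alpha)\}.
\]
This proves (Q1). Axiom (Q2) is clear from the table. If $\beta\in\Sigma\cap S$ and $-\beta\notin\Gamma_\alpha$, then $\alpha\in\Sigma$, and $\alpha,\beta$ move a common colour. So $c_{\alpha\beta}$ or $c_{\beta\alpha}$ is nonzero, which proves (Q3). Finally, if $\alpha+\beta\in\Sigma$ is of type $a_2$ or has support $\mathsf A_1\times\mathsf A_1$, then $\alpha,\beta\notin\Sigma$ by (A1) and (A2). So (Q4) holds by construction.

The roots of the system lie in $\N\Sigma$. By \eqref{tails}, the sum of the $V_\lambda$ with $\lambda\in\Gamma$ and all $v_\sigma(\lambda)\geq0$ is a subalgebra. By Lemma~\ref{lattice} it gives a quantization of a commutative algebra $\cR_1\subset\bar C$.

\textit{Sufficiency: the classical limit.} The algebra $\cR_1$ has the same weight monoid as $\cR$, so it is the coordinate ring of an affine spherical variety. Such a variety is determined by its weight monoid and its tail cone (\cite[Theorem 1.2]{Lo09b}). The tail cone of $\cR_1$ is contained in the cone spanned by $\Sigma$. It remains to show that it contains each $\sigma\in\Sigma$.

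Suppose that it does not contain $\sigma$. Choose a linear form $\ell$ on $\Xi$ which vanishes on $\sigma$ and is positive on the other spherical roots. Keep only the terms of $f_\alpha$ whose degree is proportional to $\sigma$. This defines a new action of the Lie algebra of $G$ on $\bar C$. Taking the components of highest $\ell$-degree maps each $V_\lambda\subset\cR_1$ isomorphically onto a submodule $V'_\lambda$ for the new action. By our assumption $V'_\lambda V'_\mu=V'_{\lambda+\mu}$, so $\bigoplus V'_\lambda$ is the coordinate ring of a horospherical variety (\cite{VP72}).

If $\sigma=\alpha\in S$, take $\lambda=\lambda_{D^+_\alpha}-\lambda_{D^-_\alpha}$. Then $\langle\alpha^\vee,\lambda\rangle=0$, while $f_\alpha x_\lambda\neq0$ by \eqref{inner} and \eqref{rowcol}. This is impossible on a horospherical variety.

Let $\sigma\notin S$, and let $\gamma\in\{\sigma,2\sigma\}$ be the corresponding root of the system. Let $\mathfrak p=\mathfrak l\oplus\mathfrak n$ be the standard parabolic subalgebra associated with $S^p$. Let $\mathfrak n^-$ be opposite to $\mathfrak n$, and let $\mathfrak l_0\subset\mathfrak l$ be the common kernel of the elements of $\Xi$.

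Consider the point given by $\eps$ followed by $x_\lambda\mapsto1$. It lies in the open $B$-orbit, so its isotropy algebra is
\[
\mathfrak h=\Ad(\exp\xi)(\mathfrak l_0\oplus\mathfrak n^-)\qquad\text{for some }\xi\in\mathfrak n.
\]
On the other hand, $\mathfrak h$ contains $\mathfrak l_0$. By \eqref{normal} it also contains $f_\alpha+e'_\alpha$ for each $\alpha\notin S^p$. Here $e'_\alpha$ is a nonzero root vector of weight $\gamma-\alpha$ if $c_\alpha\neq0$ and $\gamma_\alpha=\gamma$, and $e'_\alpha=0$ otherwise. It follows that $\xi$ centralizes $\mathfrak l_0$, that $\mathfrak h\cap\mathfrak p=\mathfrak l_0$, and that
\[
\Ad(\exp\xi)f_\alpha\equiv f_\alpha+e'_\alpha\pmod{\mathfrak l_0}.
\]

Decompose $\xi=\xi_1+\xi_2+\cdots$ by level. Since $\xi_1$ centralizes $[\mathfrak l,\mathfrak l]$, it is a combination of simple root vectors. Level $0$ of the congruence gives $\xi_1=0$, because $\alpha^\vee\notin\mathfrak l_0$ for $\alpha\notin S^p$. Level $1$ then gives $[\xi_2,f_\alpha]=e'_\alpha$. So $\gamma$ is a root of $G$, its root vector $e_\gamma$ occurs in $\xi$, and $e_\gamma$ centralizes $[\mathfrak l,\mathfrak l]$. We get a contradiction in each case of Table~\ref{T1}.
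\begin{itemize}
\item[-] For the supports $\mathsf A_1$, $\mathsf A_1\times\mathsf A_1$, $\mathsf B_n$ and $\mathsf D_n$, the weight $\gamma$ is not a root.
\item[-] For $\mathsf C_n$ and $\mathsf F_4$, respectively $\gamma+\alpha_1$ and $\gamma+\alpha_3$ are roots. So $e_\gamma$ does not centralize $[\mathfrak l,\mathfrak l]$.
\item[-] For $\mathsf A_n$, $n\geq2$, we have $[e_\gamma,f_\alpha]\neq0$ for both ends $\alpha$ of the support. But $e'_\alpha=0$ for one of them.
\item[-] For $\mathsf G_2$, the component of level $3$ of $\Ad(\exp\xi)f_{\alpha_1}$ is a nonzero multiple of $[e_\gamma,[e_\gamma,f_{\alpha_1}]]$, which is not zero.
\end{itemize}
Hence $\cR_1\cong\cR$.
\end{proof}

\subsubsection*{Examples}
For the complete symmetric varieties of \cite{DP83}, with a form invariant under the involution, (W1) holds and every $\kappa_\sigma$ vanishes on $\Sigma$. So all of them can be quantized.

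Many nonsymmetric varieties qualify as well. Take $\Sigma=\{\alpha_i+\alpha_{i+1}\colon 1\leq i<n\}$ in type $\mathsf A_n$. Condition (W2) holds when all the roots are oriented in the same direction, and $\tau$ is then a shift of the Dynkin diagram. For the wonderful variety with open orbit $PSL(2)^3/PSL(2)$, with three roots of equal length, it holds for the cyclic orientation, and $\tau$ has order three.

In the other direction, the proof shows that (W2) fails whenever a colour is moved by three simple roots. This excludes the $n$-combs of \cite{BP05} for $n\geq3$. Among the wonderful $\mathsf G_2$-varieties of rank one, the six-dimensional quadric can be quantized and $\mathbb P^6$ cannot.

\end{document}
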